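\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathcal E}
\newcommand{\NN}{\mathcal N}
\newcommand{\OO}{\mathcal O}
\newcommand{\Gr}{{\rm Gr}}
\newcommand{\OG}{{\rm OG}}
\newcommand{\gr}{{\rm gr}}

\begin{document}
\pagestyle{plain}
\title{Generic singularities of Schubert varieties and marked Dynkin diagrams}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A Schubert variety has a generic transversal singularity along each component of its singular locus. In type $A$ these were determined by Cortez and by Manivel. We determine them for all Schubert varieties of all simply-laced groups. They are cones over products of at most three minuscule varieties, and are indexed by $ADE$ diagrams with one marked node. There are four infinite families and nineteen exceptional cases. The proof is uniform. At every generic singular point we deduce that the tangent cone is normal and Cohen-Macaulay, we obtain formulas for the Kazhdan-Lusztig polynomial $P_{v,w}(q)$ and the $h$-polynomial $H_{v,w}(q)$, and we prove that $P_{v,w}(1)$ is at most the multiplicity.
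\end{abstract}

\maketitle

\section{Introduction}

\subsection{Overview}
Let $G$ be a complex simple algebraic group, with opposite Borel subgroups $B$ and $B_-$, maximal torus $T=B\cap B_-$, root system $\Phi$ and Weyl group $W$. Let $v\le w$ in Bruhat order. Near the $T$-fixed point $e_v$, the Schubert variety $X_w\subseteq G/B$ is the product of an affine space and the {\bf Kazhdan-Lusztig variety}
\[\NN_{v,w}=X_w\cap B_-e_v\]
\cite[Lemma~A.4]{KL79}. Two polynomials measure how singular this variety is. The Kazhdan-Lusztig polynomial $P_{v,w}(q)$ records its local intersection cohomology \cite{KL80}. The {\bf $h$-polynomial} is defined by
\[{\rm Hilb}(\gr_{\mathfrak m}\OO_{e_v,X_w},q)=H_{v,w}(q)/(1-q)^{\ell(w)},\]
so that $H_{v,w}(1)={\rm mult}_{e_v}(X_w)$.

L.~Li and A.~Yong \cite{LY} gave positive rules for both polynomials when $w$ is a covexillary permutation. They asked when the tangent cone is Cohen-Macaulay, when $P_{v,w}(1)\le {\rm mult}_{e_v}(X_w)$, and what happens in other Lie types. The problem behind their comparison is to understand how a Schubert variety becomes singular. This paper concerns the first instance of that problem. If $X_v$ is an irreducible component of the singular locus of $X_w$, then $\NN_{v,w}$ has an isolated singularity, called a {\bf generic singularity} of $X_w$. Which singularities arise in this way?

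In type $A$, the components were found by S.~Billey--G.~Warrington \cite{BW}, A.~Cortez \cite{Cortez}, C.~Kassel--A.~Lascoux--C.~Reutenauer \cite{KLR} and L.~Manivel \cite{Man1}. Cortez and Manivel \cite{Cortez,Man2} showed that the generic singularities are cones of rank one matrices and quadric cones. Their arguments rest on the combinatorics of permutations. Earlier, M.~Brion--P.~Polo \cite{BP} had treated Schubert varieties in minuscule and cominuscule $G/P$, by exhibiting a Levi subgroup that acts on the slice with a dense orbit. For general $w$ in types $D$ and $E$ there are tests for smoothness at a point \cite{Carrell,CK}, but to our knowledge the singularities themselves had not been classified. See \cite{BL} and \cite[Section~8]{WY} for surveys.

We give the classification for every simply-laced $G$. The only case checked by hand is $G=SL_4$.

\subsection{Statements of the main theorems}
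By a {\bf minuscule variety} we mean a product of flag varieties $G_i/P_i$ attached to minuscule fundamental weights, embedded by the tensor product of the corresponding representations. The $G_i$ can be taken simply-laced.

A {\bf marked diagram} $(D,\alpha)$ is a connected Dynkin diagram $D$ of type $A$, $D$ or $E$, together with a node $\alpha$. Deleting $\alpha$ leaves at most three connected diagrams, and each contains one neighbor of $\alpha$. These neighbors are minuscule nodes, so they define a minuscule variety $V(D,\alpha)$. It is the variety of lines through a point of $G/P_\alpha$; see \cite{LM}. Let $\widehat V(D,\alpha)$ be its affine cone. This cone is singular unless $\alpha$ is an end node of a diagram of type $A$. Table~\ref{table} lists the singular cases. In it, $Q^{2m}$ is a smooth quadric and $\OG(n,2n)$ is a spinor variety.

\begin{table}[h]
\renewcommand{\arraystretch}{1.25}
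\begin{tabular}{c|l}
$D$ & $V(D,\alpha)$\\ \hline
type $A$ & $\PP^a\times\PP^b$ \ $(a,b\ge1)$\\ \hline
type $D$ & $Q^{2m}$ \ $(m\ge2)$,\quad $\Gr(2,m)$ \ $(m\ge5)$,\quad $\PP^a\times Q^{2m}$ \ $(a,m\ge1)$\\ \hline
$E_6$ & $\OG(5,10)$,\quad $\Gr(3,6)$,\quad $\PP^1\times\Gr(2,5)$,\quad $\PP^1\times\PP^2\times\PP^2$\\ \hline
$E_7$ & $E_6/P_6$,\quad $\OG(6,12)$,\quad $\Gr(3,7)$,\quad $\PP^1\times\OG(5,10)$,\\
 & $\PP^1\times\Gr(2,6)$,\quad $\PP^2\times\Gr(2,5)$,\quad $\PP^1\times\PP^2\times\PP^3$\\ \hline
$E_8$ & $E_7/P_7$,\quad $\OG(7,14)$,\quad $\Gr(3,8)$,\quad $\PP^1\times E_6/P_6$,\quad $\PP^2\times\OG(5,10)$,\\
 & $\PP^1\times\Gr(2,7)$,\quad $\PP^3\times\Gr(2,5)$,\quad $\PP^1\times\PP^2\times\PP^4$
\end{tabular}
\medskip
\caption{\label{table} The generic singularities are the cones over these varieties.}
\end{table}

\begin{theorem}\label{thm:main}
Let $G$ be simply-laced, and let $X_v$ be an irreducible component of the singular locus of $X_w$. Then:
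\begin{itemize}
\item[(I)] $\NN_{v,w}\cong\widehat V(D,\alpha)$ for an entry of Table~\ref{table}.
\item[(II)] If $G$ has type $A$ or $D$, this entry is in one of the four infinite families.
\end{itemize}
Conversely, each $\widehat V(D,\alpha)$ in the table is a generic singularity of a Schubert variety for the group with diagram $D$.
\end{theorem}

The theorem covers Schubert varieties in every $G/P$ as well, by pulling back to $G/B$.

The type of the singularity can be read from Bruhat order. Write $r_\beta$ for the reflection in a root $\beta$, and set
\[\EE=\{\beta\in\Phi^-:\ v<r_\beta v\le w\}.\]
Let $\Gamma_{v,w}$ be the graph on $\EE$ in which distinct $\beta,\gamma$ are joined when both $r_\beta r_\gamma v\le w$ and $r_\gamma r_\beta v\le w$. Each $\beta\in\EE$ gives a coordinate $x_\beta$ on $B_-e_v$; see Section~2.1.

\begin{theorem}\label{thm:cone}
Under the hypotheses of Theorem~\ref{thm:main}, the functions $x_\beta$ $(\beta\in\EE)$ embed $\NN_{v,w}$ in $\C^{\EE}$ as the affine cone over a minuscule variety $V$. The coordinate points of $\PP(\C^\EE)$ are the $T$-fixed points of $V$. Two of them are joined by a line in $V$ exactly when they are joined in $\Gamma_{v,w}$.
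\end{theorem}

Let $\Pi$ be the minuscule poset of $V$, that is, the disjoint union of the minuscule posets of its factors \cite{Proctor}. Give it a natural labeling. Let $b_i$ be the number of order ideals of $\Pi$ of size $i$, with $b_{-1}=0$.

\begin{corollary}\label{cor:PH}
Under the hypotheses of Theorem~\ref{thm:main}, the tangent cone of $X_w$ at $e_v$ is normal and Cohen-Macaulay. Moreover
\[H_{v,w}(q)=\sum_{\sigma}q^{{\rm des}(\sigma)}\quad\mbox{and}\quad P_{v,w}(q)=\sum_{0\le i\le|\Pi|/2}(b_i-b_{i-1})q^i,\]
where $\sigma$ runs over the linear extensions of $\Pi$. In particular $2\le P_{v,w}(1)\le{\rm mult}_{e_v}(X_w)$.
\end{corollary}

The lower bound gives a new proof of D.~Peterson's theorem that a rationally smooth Schubert variety of simply-laced type is smooth; cf.~\cite{CK}. The upper bound answers the weaker part of \cite[Question~7.1]{LY} at generic singular points. It can fail at other points, as \cite{LY} shows for $(v,w)=(13425,34512)$.

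\begin{example}
In type $D_4$, let $s_2$ be the central node. For $v=s_1s_3s_4$ and $w=vs_2v$, the graph $\Gamma_{v,w}$ is a cube and $V=(\PP^1)^3$. Thus $P_{v,w}=1+2q$ and $H_{v,w}=1+4q+q^2$. For $v=s_2$ and $w=s_2s_1s_3s_4s_2$, the graph is a triangular prism and $V=\PP^1\times\PP^2$. Thus $P_{v,w}=1+q$ and $H_{v,w}=1+2q$.\qed
\end{example}

\begin{example}\label{exa:quadric}
In type $A_4$, let $v=14325$ and $w=45312$. The graph is an octahedron and $V=Q^4$, so $P_{v,w}=1+q^2$ and $H_{v,w}=1+q$. The marked diagram has type $D_4$, and the group $SO_6$ acting on $V$ is not a subgroup of $SL_5$.\qed
\end{example}

Example~\ref{exa:quadric} shows the main difficulty. The symmetries of $V$ need not come from $G$, so we have to construct them.

\subsection{Organization and contents}
In Section~2 we study $\Gamma_{v,w}$ through fixed loci of subtori, and we cover the smooth locus of $\NN_{v,w}$ by explicit charts. Section~3 proves Theorem~\ref{thm:cone}. There we show that the leading terms of the transition functions are quadratic, use this to construct vector fields on the tangent cone, and then rule out higher order terms. Section~4 proves Theorem~\ref{thm:main} and Corollary~\ref{cor:PH}. Section~5 describes what remains open.

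\section{The graph of a generic singularity}

\subsection{Preliminaries}
From now on $G$ is simply-laced, and $(\beta,\beta)=2$ for every root $\beta$. Let
\[\Psi=\Phi^-\cap v\Phi^-=\{\psi\in\Phi:\ h_1(\psi)>0\mbox{ and }h_2(\psi)>0\},\]
where $h_1,h_2$ are suitable integral linear forms that vanish on no root. Multiplying root subgroups in a fixed order identifies $B_-e_v$ with $\C^\Psi$, and $e_v$ with $0$. We say that the coordinate $x_\psi$ has {\bf weight} $\psi$. Put
\[Y=\NN_{v,w},\qquad R=\C[Y],\qquad d=\dim Y=\ell(w)-\ell(v).\]
The variety $Y$ is irreducible, and the weight spaces of $R$ are finite dimensional. \emph{Throughout Sections~2 and~3 we assume that $0$ is the only singular point of $Y$, and that it is singular.}

We use two standard facts about the $T$-action on $\C^\Psi$; see \cite{Carrell,CK}.
\begin{itemize}
\item[(F1)] The irreducible $T$-stable curves are the coordinate axes $C_\psi$. Every closed $T$-stable set of positive dimension contains an axis. We have $C_\psi\subseteq Y$ if and only if $\psi\in\EE$.
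\item[(F2)] If $Z$ is a smooth closed $T$-stable subvariety, then the coordinates $x_\psi$ with $C_\psi\subseteq Z$ map $Z$ isomorphically onto an affine space.
\end{itemize}

For a real subspace $M$ spanned by roots, let $Y^M\subseteq Y$ be the locus where $x_\psi=0$ for all $\psi\notin M$. It is the fixed locus of the subtorus $T_M$ annihilated by $M$. We call an irreducible component of $Y^M$ a {\bf piece} of {\bf rank} $\dim M$. The use of such fixed loci goes back to \cite{Brion,CK}, and is the geometry behind the pattern map of \cite{BB}.

\begin{lemma}\label{lem:pieces}
Distinct components of $Y^M$ meet only at $0$. Every piece of rank at most two is smooth. A singular piece of rank three contains exactly four axes, whose roots satisfy $\beta+\epsilon=\gamma+\delta$. The four corresponding coordinates identify the piece with a quadric cone
\begin{equation}\label{eqn:conifold}
x_\beta x_\epsilon=c\,x_\gamma x_\delta\qquad(c\ne0).
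\end{equation}
Each of $\beta,\epsilon$ has inner product $0$ or $1$ with each of $\gamma,\delta$.
\end{lemma}
\begin{proof}
The fixed locus of a torus on a smooth variety is smooth. Hence $Y^M\setminus0$ is smooth, which proves the first claim.

Let $G_M$ be the centralizer of $T_M$. The orbit $G_Me_v$ is the flag variety of $G_M$. Its intersection with $X_w$ is closed and stable under $B\cap G_M$, so is a union of Schubert varieties. Therefore each piece is a Kazhdan-Lusztig variety for the root system $\Phi\cap M$, and is smooth away from $0$.

In rank at most three, singular Schubert varieties occur only in type $A_3$. They are $X_{4231}$ and $X_{3412}$, with singular loci $X_{2143}$ and $X_{1324}$. In matrix coordinates, where $z_{ij}$ has weight $\varepsilon_i-\varepsilon_j$, the two slices are
\[\{z_{31}z_{42}=z_{32}z_{41}\}\quad\mbox{and}\quad\{z_{41}=0,\ z_{21}z_{42}+z_{31}z_{43}=0\}.\]
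Both have the stated form.
\end{proof}

\subsection{Squares}
Call distinct roots $\beta,\gamma\in\EE$ {\bf adjacent}, written $\beta\sim\gamma$, if $C_\beta$ and $C_\gamma$ lie in a common piece of rank two. Let $\Gamma$ be the resulting graph. We will see that $\Gamma=\Gamma_{v,w}$. Write $N(\beta)$ for the set of neighbors of $\beta$, and $N[\beta]=N(\beta)\cup\{\beta\}$.

By Lemma~\ref{lem:pieces}, a component of $Y^M$ that contains $C_\beta$ also contains $C_\gamma$ for every $\gamma\in N(\beta)\cap M$. By (F2), the axes of a smooth piece are pairwise adjacent. The axes of the piece (\ref{eqn:conifold}) form an induced $4$-cycle $\beta,\gamma,\epsilon,\delta$.

\begin{lemma}\label{lem:square}
Suppose $\gamma\sim\beta\sim\delta$, where $\gamma\neq\delta$ and $\gamma\not\sim\delta$. Then $\epsilon=\gamma+\delta-\beta$ belongs to $\EE$, and the four axes lie in a piece (\ref{eqn:conifold}). In particular $\gamma\sim\epsilon\sim\delta$ and $\epsilon\not\sim\beta$. Moreover $(\gamma-\beta,\delta-\beta)=0$.
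\end{lemma}
\begin{proof}
Let $M$ be the span of $\beta,\gamma,\delta$. The component of $Y^M$ through $C_\beta$ contains $C_\gamma$ and $C_\delta$. It is singular because $\gamma\not\sim\delta$, so Lemma~\ref{lem:pieces} applies. The last claim holds because a parallelogram inscribed in a sphere is a rectangle.
\end{proof}

Applying the lemma in both directions, we find that for adjacent $\alpha,\delta$,
\begin{equation}\label{eqn:shift}
N[\alpha]\setminus N[\delta]=\big(N[\delta]\setminus N[\alpha]\big)+(\alpha-\delta).
\end{equation}

Let $p_\beta$ be the point of $C_\beta$ with $x_\beta=1$.

\begin{lemma}\label{lem:local}
The functions $x_\gamma$ with $\gamma\in N[\beta]$ are local coordinates on $Y$ at $p_\beta$. Hence $|N[\beta]|=d$. The graph $\Gamma$ is connected and is not complete.
\end{lemma}
\begin{proof}
The torus $(\ker\beta)^\circ$ fixes $p_\beta$. Decomposing under this torus shows that $T_{p_\beta}Y/T_{p_\beta}C_\beta$ is the direct sum of the spaces $T_{p_\beta}Y^M/T_{p_\beta}C_\beta$, over the planes $M$ that contain $\beta$ and are spanned by roots. The component of $Y^M$ through $p_\beta$ is smooth. By (F2) it has coordinates $x_\gamma$ for $\gamma\in N[\beta]\cap M$, and the $x_\gamma$ with $\gamma\notin M$ vanish on it. This proves the first claim.

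Choose a rational linear form $g$ such that $g/h_1$ is injective on $\EE$. Let $\beta$ minimize $g/h_1$ on a connected component of $\Gamma$, with minimum value $t$. Then $g-th_1$ vanishes on $\beta$ and is positive on $N(\beta)$. A multiple of it defines a one-parameter subgroup that fixes $p_\beta$ and has nonnegative weights on the local coordinates there. Since $R$ embeds in the completed local ring, $g-th_1$ is nonnegative on all weights of $R$. So $\beta$ minimizes $g/h_1$ on all of $\EE$. Thus $\Gamma$ has only one component.

Suppose $\Gamma$ is complete, so that $|\EE|=d$. Consider $\phi=(x_\beta)_{\beta\in\EE}:Y\to\C^d$. By (F1), $\phi^{-1}(0)=\{0\}$, so $\phi$ is finite. The preimage of the $\beta$-axis is then a $T$-stable curve, which must be $C_\beta$. Hence $p_\beta$ is the only point in its fiber, and $\phi$ is \'etale there. So $\phi$ is finite and birational, and is therefore an isomorphism. This contradicts the assumption that $Y$ is singular.
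\end{proof}

\begin{lemma}\label{lem:twins}
\begin{itemize}
\item[(i)] If $\alpha\sim\beta$, then $N[\alpha]\ne N[\beta]$ and $(\alpha,\beta)\in\{0,1\}$.
\item[(ii)] No root in $\EE$ is the sum of two roots in $\Psi$.
\item[(iii)] $\Gamma=\Gamma_{v,w}$.
\end{itemize}
\end{lemma}
\begin{proof}
(i) Suppose $N[\alpha]=N[\beta]$. Let $\delta$ be another element of this set, and put $K=N[\delta]\setminus N[\alpha]$. Equation (\ref{eqn:shift}), for $\alpha$ and for $\beta$, gives $K+\alpha=K+\beta$. As $K$ is finite, it is empty. Thus no edge leaves $N[\alpha]$. By Lemma~\ref{lem:local}, $\EE=N[\alpha]$ has $d$ elements and $\Gamma$ is complete, a contradiction.

So some vertex is adjacent to exactly one of $\alpha,\beta$ and is different from both. By Lemma~\ref{lem:square}, the edge $\alpha\beta$ lies in a piece (\ref{eqn:conifold}). Hence $(\alpha,\beta)\in\{0,1\}$.

(ii) Suppose $\theta=\alpha+\beta\in\EE$ with $\alpha,\beta\in\Psi$, and let $M$ be their span. The flag variety $G_Me_v$ has type $A_2$. In it, $e_v$ is the smallest Schubert variety and $C_\theta$ meets the open Schubert cell. So $Y^M\cong\C^3$, and $\alpha,\beta,\theta$ form a triangle in $\Gamma$. Let $\delta$ be a further vertex adjacent to one of the three. The piece of rank three through all four axes contains a triangle, so it is smooth. Hence $\delta$ is adjacent to all three. This gives $N[\alpha]=N[\beta]$, contradicting (i).

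(iii) Let $M$ be the span of distinct $\beta,\gamma\in\EE$. If $(\beta,\gamma)\ge0$, then (ii) gives $\Psi\cap M=\{\beta,\gamma\}$. The two roots are adjacent exactly when $X_w$ contains all of $G_Me_v$. This happens exactly when $r_\beta r_\gamma v$ and $r_\gamma r_\beta v$ are both $\le w$. If $(\beta,\gamma)=-1$, then $\beta\not\sim\gamma$ by (i). In this case $r_\beta r_\gamma v\not\le w$, since the corresponding Schubert surface in $G_Me_v$ contains both axes.
\end{proof}

\begin{lemma}\label{lem:geodesic}
Let $\rho_1,\dots,\rho_k$ be the successive differences along a shortest path from $\beta$ to $\mu$ in $\Gamma$. The $\rho_i$ are pairwise orthogonal, and every reordering of them gives another such path. Consequently $(\beta,\mu)\le2-k$, and $k\le3$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:square}, two consecutive steps are orthogonal and can be interchanged. This gives the first claim. Each $(\rho_i,\rho_i)$ is $2$ or $4$, so $4-2(\beta,\mu)=\sum_i(\rho_i,\rho_i)\ge2k$. Finally $(\beta,\mu)\ge-1$, because $\mu\ne-\beta$.
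\end{proof}

\subsection{Charts}
For $\beta\in\EE$, define the linear form
\[f_\beta=\frac{h_1}{h_1(\beta)}+\frac{h_2}{h_2(\beta)}-(\beta,\,\cdot\,).\]
Then
\begin{equation}\label{eqn:extremal}
f_\beta(\beta)=0,\qquad f_\beta(\psi)>0\ \mbox{ for all }\psi\in\Psi\setminus\{\beta\}.
\end{equation}
The inequality is clear if $(\beta,\psi)\le0$. If $(\beta,\psi)=1$, then $\beta-\psi$ is a root, and it is not in $\Psi$ by Lemma~\ref{lem:twins}(ii). So $h_i(\psi)>h_i(\beta)$ for some $i$, and the inequality follows. Thus $\beta$ spans an extreme ray of the cone generated by $\Psi$; compare M.~Dyer's study of such cones \cite{Dyer}.

\begin{proposition}\label{prop:chart}
For each $\beta\in\EE$ we have $R[x_\beta^{-1}]=\C[x_\beta^{\pm1},\,x_\gamma:\gamma\in N(\beta)]$, and these $d$ generators are algebraically independent.
\end{proposition}
\begin{proof}
Grade $R[x_\beta^{-1}]$ by $f_\beta$. By (\ref{eqn:extremal}) the grading is nonnegative, and the part of degree zero is $\C[x_\beta^{\pm1}]$. The positive part $J$ is the ideal of $C_\beta\setminus0$. By Lemma~\ref{lem:local} and the $T$-action, the $x_\gamma$ with $\gamma\in N(\beta)$ generate $J/J^2$. The graded Nakayama lemma shows that they generate the ring over $\C[x_\beta^{\pm1}]$. They are independent by Lemma~\ref{lem:local}.
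\end{proof}

We call this ring the {\bf chart at $\beta$}. The {\bf degree} of a Laurent monomial in a chart is the sum of its exponents.

\section{The proof of Theorem~\ref{thm:cone}}

\subsection{Transition functions}
We do not assume that $T$ contains the dilations of $\C^\EE$. Our first task is to construct a grading.

\begin{lemma}\label{lem:expand}
Let $\epsilon$ be at distance two from $\beta$ in $\Gamma$. In the chart at $\beta$,
\[x_\epsilon=x_\beta^{-1}g_2+x_\beta^{-2}g_3+(\mbox{terms of degree at least }2),\]
where $g_2$ and $g_3$ are quadratic and cubic forms in the $x_\gamma$, $\gamma\in N(\beta)$. Moreover:
\begin{itemize}
\item[(a)] For each common neighbor $\gamma$ of $\beta$ and $\epsilon$, the monomial $x_\gamma x_{\beta+\epsilon-\gamma}$ occurs in $g_2$.
\item[(b)] If $x_{\gamma_1}x_{\gamma_2}x_{\gamma_3}$ occurs in $g_3$, then $(\beta,\epsilon)=-1$, each $(\gamma_i,\beta)=1$, and the $\gamma_i$ are pairwise orthogonal.
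\end{itemize}
\end{lemma}
\begin{proof}
A monomial $x_\beta^{-k}x_{\gamma_1}\cdots x_{\gamma_j}$ in $x_\epsilon$, with $\gamma_i\in N(\beta)$, satisfies
\[\epsilon+k\beta=\gamma_1+\dots+\gamma_j.\]
Applying $f_\epsilon$ shows that $k\ge1$. Pairing with $\beta$ gives
\[j\ \ge\ \sum_i(\gamma_i,\beta)\ =\ 2k+(\beta,\epsilon)\ \ge\ 2k-1.\]
The case $j=k=1$ is excluded by Lemma~\ref{lem:twins}(ii). So the degree $j-k$ is at least $1$, with equality only for $(k,j)=(1,2)$ and $(2,3)$.

In the second case, $(\beta,\epsilon)=-1$ and all $(\gamma_i,\beta)=1$. Then $(\gamma_i,\gamma_{i'})\ge0$ for all $i,i'$. For adjacent roots this is Lemma~\ref{lem:twins}(i). For distinct nonadjacent ones, Lemma~\ref{lem:square} gives $(\gamma_i,\gamma_{i'})=(\gamma_i-\beta,\gamma_{i'}-\beta)=0$. Since $\epsilon+2\beta$ has squared length $6$, the $\gamma_i$ are pairwise orthogonal. This proves (b).

For (a), restrict to the piece (\ref{eqn:conifold}) through the axes of $\beta,\gamma,\epsilon$ and $\delta=\beta+\epsilon-\gamma$. The chart coordinates other than $x_\beta,x_\gamma,x_\delta$ vanish on it, and there $x_\epsilon=c\,x_\gamma x_\delta/x_\beta$.
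\end{proof}

Let $\nu_\beta$ be the valuation of $\C(Y)$ that assigns to a nonzero element of the chart at $\beta$ the least degree of its monomials.

\begin{lemma}\label{lem:valuation}
The valuation $\nu_\beta$ does not depend on $\beta$.
\end{lemma}
\begin{proof}
Since $\Gamma$ is connected, it suffices to compare $\nu_\beta$ and $\nu_\gamma$ for $\beta\sim\gamma$. By Lemma~\ref{lem:expand}, $\nu_\beta(x_\mu)=1$ for all $\mu\in N[\gamma]$. It remains to show that the lowest degree parts of these $d$ functions, in the chart at $\beta$, are algebraically independent.

Take their differentials at the point where $x_\beta=x_\gamma=1$ and the other chart coordinates vanish. If $\mu\in N[\beta]$, we get $dx_\mu$. Otherwise Lemma~\ref{lem:expand} gives a nonzero multiple of $dx_{\mu+\beta-\gamma}$. Indeed, the monomials of $g_2$ and $g_3$ are squarefree, and all but $x_\gamma x_{\mu+\beta-\gamma}$ vanish to second order at this point. By (\ref{eqn:shift}), these differentials form a basis.
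\end{proof}

Call this valuation $\nu$. It is $T$-invariant, and $\nu(x_\beta)=1$ for every $\beta\in\EE$. Let $y_\beta$ be the class of $x_\beta$ in the associated graded domain $\gr_\nu\C(Y)$. Put
\[S=\C[y_\beta:\beta\in\EE]\subseteq\gr_\nu R,\qquad V={\rm Proj}\,S\subseteq\PP(\C^\EE).\]
By Proposition~\ref{prop:chart},
\begin{equation}\label{eqn:grchart}
\gr_\nu R\ \subseteq\ \C[y_\beta^{\pm1},\,y_\gamma:\gamma\in N(\beta)]\ =\ S[y_\beta^{-1}].
\end{equation}
So $V$ is a smooth irreducible projective variety. It is covered by affine spaces $V_\beta=\{y_\beta\ne0\}$ with coordinates $z_\gamma=y_\gamma/y_\beta$, $\gamma\in N(\beta)$.

The weights $\gamma-\beta$ of these coordinates are nonzero and pairwise nonproportional, because a line meets a sphere in at most two points. Hence the origin $o_\beta$ is the only $T$-fixed point of $V_\beta$, and the $T$-stable curves in $V_\beta$ are its axes. For the same reason, $y_\mu$ vanishes on the $z_\gamma$-axis unless $\mu\in\{\beta,\gamma\}$. Thus $o_\beta$ is a coordinate point, and the $T$-stable curves of $V$ are the lines joining $o_\beta$ and $o_\gamma$ for $\beta\sim\gamma$.

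\begin{lemma}\label{lem:nocubic}
In Lemma~\ref{lem:expand}, $g_3=0$.
\end{lemma}
\begin{proof}
In $S$ we have
\begin{equation}\label{eqn:cubic}
y_\beta^2\,y_\epsilon=y_\beta\,g_2(y)+g_3(y).
\end{equation}
Suppose that $y_{\gamma_1}y_{\gamma_2}y_{\gamma_3}$ has coefficient $a\ne0$ in $g_3$. Then $\gamma_1+\gamma_2+\gamma_3=\epsilon+2\beta$, and Lemma~\ref{lem:expand}(b) applies. Up to renumbering there are three cases.

In the first two cases we expand (\ref{eqn:cubic}) in the coordinates $z_\mu$ of $V_{\gamma_1}$. There $y_{\gamma_1}=1$, and $y_\mu=z_\mu$ for $\mu\sim\gamma_1$. By weights, every other $y_\mu$ has no constant or linear term.

\smallskip\noindent\emph{Case 1: $\gamma_1\sim\gamma_2$ and $\gamma_1\sim\gamma_3$.}
Apart from $g_3$, the terms of (\ref{eqn:cubic}) are divisible by $z_\beta$. The coefficient of $z_{\gamma_2}z_{\gamma_3}$ in $g_3$ is $a$. So $a=0$, a contradiction.

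\smallskip\noindent\emph{Case 2: $\gamma_1\sim\gamma_2$, and $\gamma_3$ is adjacent to neither.}
By Lemma~\ref{lem:square}, $\mu=\gamma_1+\gamma_3-\beta$ is adjacent to $\gamma_1$ but not to $\beta$. Consider the monomial $z_\beta z_{\gamma_2}z_\mu$. It does not occur on the left of (\ref{eqn:cubic}).

It does not occur in $y_\beta g_2$ either. It could only come from a monomial $y_{\gamma_2}y_\mu$ or $y_{\gamma_1}y_{\gamma_2+\gamma_3-\beta}$ of $g_2$. But neither $\mu$ nor $\gamma_2+\gamma_3-\beta$ is adjacent to $\beta$.

The form $g_3$ involves neither $y_\beta$ nor $y_\mu$. So there our monomial can only come from $y_{\gamma_1}y_{\gamma_2}y_{\gamma_3}$. By Lemma~\ref{lem:expand}(a), $z_\beta z_\mu$ does occur in $y_{\gamma_3}$. Again $a=0$.

\smallskip\noindent\emph{Case 3: no two of the $\gamma_i$ are adjacent.}
For any common neighbor $\delta$ of $\beta$ and $\epsilon$, Lemma~\ref{lem:square} gives $(\delta,\beta)+(\delta,\epsilon)=2+(\beta,\epsilon)=1$. Replacing $\delta$ by $\beta+\epsilon-\delta$ if necessary, we may assume $(\delta,\beta)=0$ and $(\delta,\epsilon)=1$. Then $\sum_i(\gamma_i,\delta)=1$.

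If $\gamma_i\not\sim\delta$, then $(\gamma_i-\beta,\delta-\beta)=0$, which says $(\gamma_i,\delta)=-1$. So at least two of the $\gamma_i$ are adjacent to $\delta$, say $\gamma_1$ and $\gamma_2$. Now $(\gamma_1-\delta,\gamma_2-\delta)=0$ gives $(\gamma_1+\gamma_2,\delta)=2$. Hence the root $\gamma_1+\gamma_2-\beta$ has inner product $2$ with $\delta$, and so equals $\delta$. But this root is not adjacent to $\beta$, a contradiction.
\end{proof}

\subsection{Vector fields}
We now show that the translations of each $V_\beta$ extend to $V$. The link between such translations and fundamental forms is familiar from work on Euler-symmetric varieties; cf.~\cite{FH,LM}.

\begin{proposition}\label{prop:minuscule}
The variety $V$ is minuscule, and $S=\bigoplus_{n\ge0}H^0(V,\OO(n))$.
\end{proposition}
\begin{proof}
Fix $\beta\in\EE$ and $\gamma\sim\beta$. Consider the vector field $\partial=\partial/\partial z_\gamma$ on $V_\beta$.

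We first check that $\partial$ is regular on $V_\delta$ for each $\delta\sim\beta$. A coordinate on $V_\delta$ has the form $y_\mu/y_\delta=g/z_\delta$, where $g=y_\mu/y_\beta$ and $\mu$ is at distance at most two from $\beta$. By Lemma~\ref{lem:nocubic}, $g$ is a polynomial of degree at most two on $V_\beta$. Now
\[\partial\Big(\frac g{z_\delta}\Big)=\frac{\partial g}{z_\delta}-(\partial z_\delta)\,\frac{y_\mu}{y_\delta}\,\frac{y_\beta}{y_\delta}.\]
Since $\partial g$ has degree at most one, $\partial g/z_\delta$ is a linear combination of the functions $y_\eta/y_\delta$ with $\eta\in N[\beta]$. So both terms are regular on $V_\delta$.

Next, each irreducible component $\Delta$ of the divisor $V\setminus V_\beta$ meets one of these $V_\delta$. As $\Delta$ is $T$-stable and projective, it contains a fixed point $o_\mu$. Choose $\mu$ closest to $\beta$, and suppose the distance is at least two. By Lemma~\ref{lem:geodesic}, $\mu$ has two neighbors $\mu',\mu''$ closer to $\beta$, with $\mu'-\mu$ orthogonal to $\mu''-\mu$. On $V_\mu$, the divisor $\Delta$ is defined by a weight vector that vanishes at the origin. By the choice of $\mu$, this function vanishes identically on neither the $z_{\mu'}$-axis nor the $z_{\mu''}$-axis. Its weight is therefore a positive multiple of both $\mu'-\mu$ and $\mu''-\mu$, which is absurd.

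Thus $\partial$ is regular outside a set of codimension two, and hence on all of $V$. So global vector fields span the tangent space at every $T$-fixed point. The locus where they do not span is closed and $T$-stable, so it is empty. Therefore $V$ is homogeneous under $G'={\rm Aut}(V)^\circ$. Since $V$ is rational, $G'$ is semisimple and $V=G'/P'$, by the Borel--Remmert theorem \cite{BR}.

Choose a maximal torus $T'$ of $G'$ containing the image of $T$. As $T$ has only finitely many fixed points and stable curves, $T'$ has the same ones. Let $\lambda$ be the weight of $\OO(1)$. For each root $\alpha$ of $G'$ outside the Levi subgroup of $P'$, there is a $T'$-stable curve of degree $|\langle\lambda,\alpha^\vee\rangle|$. All these curves are lines, so $\lambda$ is minuscule on each simple factor.

It follows that $\dim H^0(V,\OO(1))$ is the number of fixed points, which is $|\EE|$. The $y_\beta$ have distinct weights, so they form a basis. Flag varieties are projectively normal, and this gives the last claim.
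\end{proof}

\subsection{Rigidity}
By (\ref{eqn:grchart}) and Proposition~\ref{prop:minuscule},
\[S\ \subseteq\ \gr_\nu R\ \subseteq\ \bigcap_{\beta\in\EE}S[y_\beta^{-1}]\ =\ S.\]
So $\gr_\nu R=S$. Let $\C[{\bf t}]$ be the polynomial ring in variables $t_\beta$ of weight $\beta$ and degree one, for $\beta\in\EE$. Weight spaces are finite dimensional, so $t_\beta\mapsto x_\beta$ defines a surjection $\C[{\bf t}]\to R$. Let $I$ be its kernel. The lowest degree forms of the elements of $I$ span the ideal $I_0$ of $V$. To finish the proof of Theorem~\ref{thm:cone}, we show that $I=I_0$. The argument is the usual one for deformations of cones \cite{Schl}, combined with (\ref{eqn:extremal}).

Since $R$ and $S$ have the same weight multiplicities, it suffices to show $I_0\subseteq I$. Suppose not. Then there is a largest $k\ge1$ with the following property: each $g\in I_0$ that is homogeneous for weight and degree, say of degree $n$, has a lift in $I$ of the same weight and of the form
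\[g+g'+(\mbox{terms of degree}>n+k),\qquad g'\mbox{ homogeneous of degree }n+k.\]
Two such lifts have terms $g'$ that differ by an element of $I_0$. So $g\mapsto g'$ defines a $\C[{\bf t}]$-linear map $\varphi:I_0\to S$ that preserves weight and raises degree by $k$. If $\varphi$ were zero, subtracting a lift of $g'$ would increase $k$. Hence $\varphi\ne0$.

The map $\varphi$ gives a section of $N_V(k)$, where $N_V$ is the normal bundle of $V$ in $\PP(\C^\EE)$. The tangent bundle $T_V$ of a minuscule variety is a direct sum of irreducible homogeneous bundles that are globally generated. By Bott's theorem \cite{Bott},
\[H^1(V,\OO(k))=H^1(V,T_V(k))=0.\]
The Euler sequence and the normal bundle sequence now show that
\[H^0(V,\OO(k+1))^{\oplus\EE}\longrightarrow H^0(V,N_V(k))\]
is surjective. As $S$ is a domain, $\varphi$ is determined by its section. Therefore
\[\varphi=\sum_{\beta\in\EE}a_\beta\,\frac{\partial}{\partial t_\beta}\qquad\mbox{with }a_\beta\in S_{k+1}.\]
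Since $\varphi$ preserves weight, we may take $a_\beta$ to have weight $\beta$. By (\ref{eqn:extremal}), no monomial of degree at least two has weight $\beta$. So $\varphi=0$, a contradiction.

Thus $Y$ is the affine cone over $V$. The fixed points and lines of $V$ were found in Section~3.1, and $\Gamma=\Gamma_{v,w}$ by Lemma~\ref{lem:twins}(iii). This proves Theorem~\ref{thm:cone}.\qed

\section{The list of singularities}

\subsection{Proof of Theorem~\ref{thm:main}(I)}
Write $V=G'/P'$ with $G'$ simply-laced, and let $W'$ be its Weyl group. The fixed points of $V$ correspond to the weights of a minuscule representation of $G'$. Restricting from $T'$ to $T$ gives an affine bijection from this set of weights onto $\EE$. Two weights are adjacent when they differ by a root of $G'$, and the squared distance between any two is twice their distance in the graph.

The diameter of $\Gamma$ is the sum of the diameters for the factors of $V$. These are
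\[\begin{array}{c|ccccc}
\mbox{factor}&\Gr(k,n)&Q^{2m}&\OG(n,2n)&E_6/P_6&E_7/P_7\\ \hline
\mbox{diameter}&\min(k,n-k)&2&\lfloor n/2\rfloor&2&3
\end{array}\]
By Lemmas~\ref{lem:local} and~\ref{lem:geodesic}, $\Gamma$ has diameter two or three.

\smallskip\noindent\emph{Case 1: diameter two.}
Then $V$ is $\PP^a\times\PP^b$, $\Gr(2,m)$, $Q^{2m}$, $\OG(5,10)$ or $E_6/P_6$. All of these are in Table~\ref{table}.

\smallskip\noindent\emph{Case 2: diameter three.}
The group $W'$ is transitive on the edges belonging to any one factor, and a shortest path of length three uses every factor. So every edge lies on such a path. Two roots of $\EE$ are at squared distance at most $6$. By Lemma~\ref{lem:geodesic}, every edge therefore has squared length $2$, and the bijection above is an isometry.

Under it, the simple roots of $G'$ correspond to vectors $\rho_i$ with the same inner products. Each $\rho_i$ is a root of $G$, being the difference of two roots with inner product $1$. The function $\beta\mapsto(\beta,\rho_i)$ on $\EE$ corresponds to pairing with the $i$th simple root of $G'$. Indeed, the two functions differ by a constant, and both equal $-1$ at the start of an edge with direction $\rho_i$.

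Let $\alpha\in\EE$ correspond to the lowest weight. Then $(\alpha,\rho_i)=-1$ at the minuscule node of each factor, and $(\alpha,\rho_i)=0$ otherwise. The barycenter of $\EE$ lies in $\alpha+{\rm span}(\rho_i)$ and is orthogonal to every $\rho_i$. It is nonzero, since $h_1$ is positive on $\EE$. Hence $\alpha\notin{\rm span}(\rho_i)$.

So $\alpha$ and the $\rho_i$ are linearly independent roots with pairwise nonpositive inner products. They form a base of an irreducible root subsystem of $\Phi$. If $D$ is its diagram, then $V=V(D,\alpha)$.\qed

\subsection{Proof of Theorem~\ref{thm:main}(II)}
We may regard $\Phi$ as a subsystem of some $D_n$. In Case~2 above, $D$ then has type $A$ or $D$. In Case~1 we must exclude $\OG(5,10)$ and $E_6/P_6$. The graph of the former occurs in that of the latter as the neighbors of a vertex. So in either case $\EE$ contains sixteen points
\[u_0+\tfrac12(\pm u_1\pm u_2\pm u_3\pm u_4\pm u_5)\qquad\mbox{(an even number of minus signs)},\]
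two of which are adjacent exactly when they differ in two signs.

By Lemma~\ref{lem:square}, $\pm u_i\pm u_j$ is orthogonal to $\pm u_k\pm u_l$ whenever $i,j,k,l$ are distinct. Hence $u_1,\dots,u_5$ are pairwise orthogonal. They are also orthogonal to $u_0$, because all sixteen points have the same length.

Put $a_i=(u_i,u_i)$. By Lemma~\ref{lem:twins}(i), $a_i+a_j\in\{2,4\}$ for $i\ne j$. Up to order, this leaves
\[(a_1,\dots,a_5)=(1,1,1,1,1),\quad(1,1,1,1,3),\quad(2,2,2,2,2),\quad(2,2,2,2,0).\]
The last two are impossible, since $a_1+a_2+a_3+a_4$ is a squared distance in $\EE$ and so is at most $6$.

Thus the vectors $\pm u_i\pm u_j$ with $i<j\le4$ form a subsystem $D_4$ of $\Phi$. Our sixteen roots project to sixteen distinct unit vectors in its span. But every $D_4$ subsystem of $D_n$ is supported on four coordinates, and the roots of $D_n$ project to only eight unit vectors there. This is a contradiction.\qed

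\subsection{Proof of the converse in Theorem~\ref{thm:main}}
These are the examples of \cite{BP}; we recall the argument. Let $G$ have diagram $D$. Let $P$ be the maximal parabolic subgroup for $\alpha$, with Levi subgroup $L$. The one-dimensional Schubert variety $C\subseteq G/P$ is $B$-stable, so $PC=LC$ is a Schubert variety.

The exponential map identifies the opposite big cell of $G/P$, $L$-equivariantly, with a subalgebra of ${\rm Lie}(G)$. There $LC$ becomes the $L$-span, in the sense of orbits, of the root line for $-\alpha$. This is the cone $\widehat V(D,\alpha)$. Let $X_w$ be the preimage of $LC$ in $G/B$, and let $v$ be the longest element of the Weyl group of $L$. Then $\NN_{v,w}\cong\widehat V(D,\alpha)$. The singularity is isolated, so $X_v$ is a component of the singular locus.\qed

\subsection{Proof of Corollary~\ref{cor:PH}}
By Theorem~\ref{thm:cone}, the tangent cone is ${\rm Spec}\,S$ times an affine space. The homogeneous coordinate ring of a flag variety is normal and Cohen-Macaulay \cite{Raman}.

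By standard monomial theory \cite{Seshadri}, $\dim S_n$ is the number of multichains of $n$ order ideals of $\Pi$. This is the number of order-preserving maps $\Pi\to\{1,\dots,n+1\}$. The formula for $H_{v,w}$ now follows from the theory of $P$-partitions \cite[Section~3.15]{EC1}.

The local intersection cohomology at the vertex of a cone over a smooth projective variety is the primitive cohomology of that variety. Since $b_i=\dim H^{2i}(V)$, this gives the formula for $P_{v,w}$.

Consequently $P_{v,w}(1)$ is the middle Betti number $b_{\lfloor|\Pi|/2\rfloor}$, which is the largest of the $b_i$. It is at least $2$, because $\sum_ib_i=|\EE|>d=|\Pi|+1$. Every order ideal of size $\lfloor|\Pi|/2\rfloor$ is an initial segment of a linear extension, and each linear extension has one initial segment of that size. Hence $P_{v,w}(1)\le H_{v,w}(1)$.\qed

\section{Concluding remarks}

Theorem~\ref{thm:main} determines what happens along a component of the singular locus. It does not list the components. For a given $w$, they can be found by the Carrell--Peterson criterion \cite{Carrell}, and Theorem~\ref{thm:cone} strongly restricts the possibilities.

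\begin{problem}
In types $D$ and $E$, describe the pairs $(v,w)$ that give each entry of Table~\ref{table}, as \cite{BW,Cortez,KLR,Man1} do in type $A$.
\end{problem}

The coefficientwise comparison of $P_{v,w}$ and $H_{v,w}$, proved in \cite{LY} for covexillary $w$, does not extend to all generic singular points. The cone over $Q^{2m}$ has $P_{v,w}=1+q^m$ and $H_{v,w}=1+q$. So it is the inequality at $q=1$ that holds uniformly.

Finally, we have not treated groups that are not simply-laced. Lemma~\ref{lem:pieces} fails for them already in rank two, since the surface $xy=z^2$ occurs in type $C_2$. The base of the cone may then contain $T$-stable conics, so new varieties have to be added to the table.

\begin{problem}
Classify the generic singularities of Schubert varieties in types $B$, $C$ and $F_4$.
\end{problem}

\end{document}
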